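\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{times,geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\grad}{\mathrm{grad}}
\newcommand{\trace}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bg}{\bar g}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
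\newcommand{\fg}{\mathfrak{g}}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE\bfseries Generic instability of Ricci solitons}\\[3mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the basin of a compact shrinking Ricci soliton, that is, the set of all metrics whose Ricci flow converges to it up to scaling and diffeomorphisms. We show that the basin of a soliton of index $d$ has codimension at least $d$, so that a generic Ricci flow cannot converge to a linearly unstable soliton. The corresponding statement for dynamically unstable solitons is false: in dimension eight, and in infinitely many other dimensions, we construct dynamically unstable Einstein metrics which attract a $C^0$-open set of metrics. For neutrally stable solitons satisfying a nondegeneracy condition, we determine exactly when the basin has interior points. For the Fubini-Study metric it has none.
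\end{abstract}

\section{Introduction}
A compact Riemannian manifold $(M,\bg)$ is a shrinking Ricci soliton if
\begin{align*}
\ric_{\bg}+\nabla^2f=\frac{1}{2\tau}\bg
\end{align*}
for a function $f$ and a number $\tau>0$. The Ricci flow $\dot g=-2\ric_g$ changes such a metric only by scaling and diffeomorphisms. These solitons are the critical points of Perelman's shrinker entropy $\nu$, which never decreases along the flow \cite{Per02}. The number of positive eigenvalues of $\nu''$ is the index of the soliton. A soliton is linearly stable if its index is zero, and linearly unstable otherwise.

Extending work of Haslhofer and M\"uller on Ricci-flat metrics \cite{HM14}, Kr\"oncke \cite[Theorems 1.2 and 1.3]{Kro15} proved the following dichotomy. If $\bg$ is a local maximizer of $\nu$, it is dynamically stable: the normalized flow of every nearby metric converges modulo diffeomorphisms to a nearby soliton. Otherwise it is dynamically unstable: some nontrivial ancient flow comes out of it. Limit solitons are unique \cite{SW15,CMZ21}. Recently, Choi and Lai \cite{CL25} and Li \cite{Li26} parametrized large classes of these ancient flows and determined the possible rates of convergence.

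Dynamical instability provides one flow which leaves the soliton. It does not say how many flows arrive there. One expects that only stable solitons arise from generic initial data, see the introduction of Kim and Ozuch \cite{KO26}. They also ask, for asymptotically conical solitons of index $d$, whether the corresponding initial data form a submanifold of codimension $d$. For the mean curvature flow, generic avoidance of unstable shrinkers is studied in \cite{CM12,CCMS24,SX21}. These works use the positivity of a first eigenfunction, which has no counterpart for the Ricci flow. In this paper we treat the problem for compact Ricci solitons.

\begin{defn}
Let $\cM$ be the space of smooth metrics on $M$ with the $C^\infty$-topology. For $g\in\cM$, let $g(t)$, $t\in[0,T)$, be its maximal Ricci flow. The basin $\cB(\bg)$ consists of all $g$ such that $c_i\varphi_i^*g(t_i)\to\bg$ smoothly for some times $t_i\to T$, numbers $c_i>0$ and diffeomorphisms $\varphi_i$.

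We call $\bg$ generically unstable if the union of the basins of all solitons in some neighbourhood of $\bg$ is nowhere dense in $\cM$. We call a subset of $\cM$ null if it has outer measure zero for every Gaussian measure of full support on $C^\infty(S^2M)$.
\end{defn}

By Kr\"oncke's dichotomy, generic instability implies dynamical instability. Note that it concerns all initial metrics, however far from $\bg$ they are.

\begin{thm}[Generic instability]\label{ThmA}
Let $(M,\bg)$ be a compact shrinking Ricci soliton of index $d\geq1$. Then $\bg$ is generically unstable. Near each of its points, $\cB(\bg)$ is contained in a $C^1$-submanifold of codimension $d$. If $\bg$ has no infinitesimal solitonic deformations, $\cB(\bg)$ is itself such a submanifold.

Moreover, the union of the basins of all linearly unstable shrinking solitons on $M$ is meagre and null.
\end{thm}

No integrability is assumed. The theorem applies, for example, to products of positive Einstein manifolds \cite{CHI04} and to K\"ahler-Ricci solitons with $\dim H^{1,1}>1$ \cite{HM11}. The natural strengthening of Kr\"oncke's instability theorem would be that every soliton which is not a local maximizer of $\nu$ is generically unstable. This is false.

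\begin{thm}[Unstable solitons which attract an open set]\label{ThmB}
For every $m\geq3$ there is a compact Einstein manifold $(M,\bg)$ of dimension $m^2-1$ and positive scalar curvature which is not a local maximizer of $\nu$, hence dynamically unstable, but whose basin contains a nonempty $C^0$-open subset of $\cM$.
\end{thm}

So local maximality of $\nu$ does not decide which solitons can be perturbed away. To state what does, let $\bg$ be linearly stable and let $K$ be its space of infinitesimal solitonic deformations. Lyapunov-Schmidt reduction turns $\nu-\nu(\bg)$ into an analytic function $F$ near $0\in K$, see Section \ref{neutral}. If $F\equiv0$, we are in the integrable case, which is dynamically stable by \cite[Theorem 1.4]{Kro15}. Otherwise, let $P$ be the first nonzero homogeneous term of $F$ and $p\geq3$ its degree. Let $\Sigma\subset K$ be the unit sphere. We denote by $\Sigma_-$ the set of initial points of those solutions of $\theta'=\grad(P|_\Sigma)(\theta)$ along which $P$ has a negative limit.

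\begin{thm}[The neutrally stable case]\label{ThmC}
Let $(M,\bg)$ be a linearly stable compact shrinking Ricci soliton with $F\not\equiv0$.
\begin{enumerate}
\item[(i)] If $\Sigma_-$ has interior points in $\Sigma$, then $\cB(\bg)$ contains a $C^0$-open subset of $\cM$ with $\bg$ in its closure. For each $g$ in this set,
\begin{align}\label{rate}
\nu(\bg)-\nu(g(t))\asymp|\log(T-t)|^{-\frac{p}{p-2}}\qquad\text{as }t\to T.
\end{align}
\item[(ii)] Suppose that
\begin{align}\label{H}
\nabla^2P(x)\text{ has a positive eigenvalue whenever }x\neq0\text{ and }\nabla P(x)=0.
\end{align}
If $\Sigma_-$ has no interior points, then $\bg$ is generically unstable. If $\Sigma_-$ has measure zero, then $\cB(\bg)$ is also null.
\end{enumerate}
\end{thm}

In particular, a negative \emph{local} maximum of $P|_\Sigma$ suffices to attract an open set. Condition \eqref{H} is empty if the origin is the only critical point of $P$. We need its more general form for the complex projective spaces of odd complex dimension. Kr\"oncke \cite{Kro13} and Knopf and \v{S}e\v{s}um \cite{KS19} showed that the Fubini-Study metric is dynamically unstable, although it is linearly stable.

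\begin{thm}\label{ThmD}
For all $m\geq2$, $(\CP^m,g_{fs})$ is generically unstable and its basin is null.
\end{thm}

We do not know whether the meagre set in Theorem \ref{ThmA} is nowhere dense. We also give no complete criterion when \eqref{H} fails, and we do not treat noncompact solitons.

\section{Notation and conventions}
The manifold $M$ is closed, connected and of dimension $n$, and all solitons are shrinking. Two smooth metrics are called equivalent if they differ by scaling and a diffeomorphism. Our signs are those of \cite{Kro15}. Thus the weighted Laplacian $\Delta_f$ is nonnegative, and the weighted divergence is $\delta_fh=\delta h+h(\grad f,\cdot)$. We write $a\asymp b$ if $a/b$ lies between two positive constants. The letter $C$ denotes constants which may change from line to line.

We fix an integer $s>\frac n2+10$ and write $H^j$ for the Sobolev spaces of symmetric $(0,2)$-tensors. A $C^1$-submanifold of $\cM$ of codimension $d$ is a set which is locally the set of smooth zeros of a $C^1$-submersion from an open subset of $H^{s+2}$ to $\R^d$.

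\section{The shrinker entropy and the flow on a slice}
Let $\bg$ be a soliton, scaled so that $\tau=1$. We first recall some facts from \cite[Section 3, Lemma 4.1 and Theorem 4.4]{Kro15}. For $g$ in a $C^{2,\alpha}$-neighbourhood of $\bg$, the pair $(f_g,\tau_g)$ which realizes $\nu(g)$ is the only solution of the Euler-Lagrange equations near $(f,1):=(f_{\bg},\tau_{\bg})$. Both this pair and $\nu(g)$ depend analytically on $g$. The implicit function argument given there applies equally in Sobolev spaces, so $g\mapsto f_g$ is also analytic with respect to the $H^{s+1}$-norms. Put
\begin{align*}
(h,k)_g=\frac{1}{(4\pi\tau_g)^{n/2}}\int_M\langle h,k\rangle_ge^{-f_g}\,dV_g,\qquad E(g)=\frac12g-\tau_g(\ric_g+\nabla^2f_g),
\end{align*}
and $(\cdot,\cdot)=(\cdot,\cdot)_{\bg}$. Then $\nu'_g(k)=(E(g),k)_g$. The invariance of $\nu$ gives
\begin{align}\label{orth}
(E(g),L_Xg+ag)_g=0
\end{align}
for all vector fields $X$ and all $a\in\R$. For some $\sigma\in[\frac12,1)$, the Lojasiewicz-Simon inequality
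\begin{align}\label{LS}
|\nu(g)-\nu(\bg)|^\sigma\leq C\|E(g)\|_{L^2}
\end{align}
holds near $\bg$. In particular, nearby solitons have the same entropy as $\bg$.

The orthogonal complement of the tensors $L_X\bg+a\bg$ is
\begin{align*}
V=\left\{h\in C^\infty(S^2M)\mid\delta_fh=0,\ (h,\bg)=0\right\}.
\end{align*}
It is preserved by the self-adjoint elliptic operator $N=-\frac12\Delta_f+\mathring R$, and $dE_{\bg}=N$ on $V$ by the second variation formula of \cite{CZ12}. The index is the number of positive eigenvalues of $N|_V$, and $K=\ker N|_V$. We fix $\Lambda$ with $\Lambda-N\geq1$ and use the norms $\|h\|_j^2=((\Lambda-N)^jh,h)$ on $H^j$. Let $V^j$ be the closure of $V$ in $H^j$.

Let $\mathfrak X^j$ be the space of $H^j$-vector fields orthogonal to the Killing fields of $\bg$. For $g=\bg+h$, consider
\begin{align*}
J_h:V^j\times\mathfrak X^{j+1}\times\R\to H^j,\qquad J_h(v,X,a)=v+L_Xg+ag.
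\end{align*}
Since $X\mapsto\delta_fL_X\bg$ is elliptic, $J_0$ is an isomorphism for all $j\geq0$. For $0\leq j\leq s-1$ we have $\|J_h-J_0\|\leq C\|h\|_s$. For these $j$ and small $h\in V^s$, let $\Pi_h:H^j\to V^j$ be the first component of $J_h^{-1}$. It depends analytically on $h$, and $\Pi_0$ is the orthogonal projection. We need the following version of Ebin's slice theorem \cite{Eb70}.

\begin{lem}\label{slice}
There is a $C^1$-map $\cS$ from an $H^{s+2}$-neighbourhood of $\bg$ to $V^s$ such that $\cS(\bg+h)=h$ for $h\in V$. If $g$ is smooth, then $\bg+\cS(g)$ is smooth and equivalent to $g$.
\end{lem}
\begin{proof}
Put $\varphi_X(x)=\exp^{\bg}_xX(x)$. The map $(g,X,c)\mapsto c\varphi_X^*g-\bg$ from $H^{s+2}\times\mathfrak X^{s+1}\times\R$ to $H^s$ is $C^1$ near $(\bg,0,1)$, see \cite{IKT13}. Its derivative with respect to $(X,c)$ at this point induces an isomorphism onto $H^s/V^s$, because $J_0$ is invertible. The implicit function theorem gives locally unique $X(g),c(g)$ with $\cS(g):=c\varphi_X^*g-\bg\in V^s$. Uniqueness implies $\cS(\bg+h)=h$.

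For smooth $g$, the equation $\delta_f(c\varphi^*g)=\delta_f\bg$ is a second order system for $\varphi$ with smooth coefficients. Its linearization $Y\mapsto\delta_fL_Y(\bg+\cS(g))$ is elliptic. Hence $\varphi_X$ is smooth.
\end{proof}

We now project the gradient of $\nu$ to the slice and consider
\begin{align}\label{flow}
\dot h=G(h):=\Pi_hE(\bg+h).
\end{align}
A similar equation, without the normalization of scale, is used in \cite{Li26}.

\begin{lem}\label{wellposed}
Equation \eqref{flow} defines a local semiflow $\Phi_t$ near $0\in V^s$, whose solutions continue as long as they stay in a fixed small ball. The map $\Phi=\Phi_1$ is smooth near $0$ with $d\Phi_0=e^N$, and $\|\Phi_th\|_s\leq C\|h\|_s$ for $t\leq1$. Along solutions in this ball,
\begin{align}\label{energy}
\|h(t)\|_s^2\leq\|h(0)\|_s^2+C\sup_{[0,t]}\|h\|_0^2.
\end{align}
\end{lem}
\begin{proof}
Let $\xi(h)$ be the orthogonal projection of $\grad_gf_g$ to the Killing fields of $\bg$. It depends smoothly on $h\in V^s$. Since $\Pi_h$ annihilates $g$ and $L_Xg$ for $X\in\mathfrak X^1$,
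\begin{align}\label{Gform}
G(h)=-\tau_g\Pi_h\left(\ric_g+\tfrac12L_{\xi(h)}h\right).
\end{align}
We have $\ric_g=\ric_{\bg}+B(h)h$, where $B(h)$ is a linear second order operator whose coefficients are smooth functions of $h$ and $\nabla h$. Moreover, $h\mapsto\Pi_h\ric_{\bg}$ is a smooth map $V^s\to V^{s-1}$ which vanishes at $0$. As $dG_0=N$, it follows that
\begin{align*}
G(h)=Nh+A(h)h,
\end{align*}
where $A$ is a smooth map from a ball in $V^s$ to the bounded operators $V^{s+1}\to V^{s-1}$, and $A(0)=0$.

Let $\mathbb E=L^2(0,1;V^{s+1})\cap H^1(0,1;V^{s-1})$, which embeds into $C([0,1];V^s)$. The map $h\mapsto(\dot h-G(h),h(0))$ from $\mathbb E$ to $L^2(0,1;V^{s-1})\times V^s$ is smooth near $0$. Its derivative at $0$ is invertible, as one sees by expanding in eigentensors of $N$. The inverse function theorem gives a unique small solution in $\mathbb E$, which depends smoothly on $h(0)$.

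If $\|h\|_s$ is small, then by interpolation
\begin{align*}
\frac12\frac{d}{dt}\|h\|_s^2\leq-\|h\|_{s+1}^2+\Lambda\|h\|_s^2+C\|h\|_s\|h\|_{s+1}^2\leq-\frac12\|h\|_{s+1}^2+C\|h\|_0^2.
\end{align*}
This proves \eqref{energy}. It also shows that a solution which stays small in $V^s$ is small in $\mathbb E$ on every unit interval. Such solutions are therefore unique and can be concatenated.
\end{proof}

\begin{lem}\label{corr}
Let $h(t)$ be a solution of \eqref{flow} in a small ball of $V^s$ such that $g=\bg+h(0)$ is smooth. Then $\bg+h(t)$ is isometric to $c(t)g(\vartheta(t))$ for increasing functions $c$ and $\vartheta$. If $h(t)\to0$ as $t\to\infty$, then $g\in\cB(\bg)$, $\vartheta(t)\to T$ and $|\log(T-\vartheta(t))|\asymp t$.
\end{lem}
\begin{proof}
By \eqref{Gform}, $G(h)=-\tau_{\bg+h}\ric_{\bg+h}+L_X(\bg+h)+a(\bg+h)$. Here the vector field $X\in H^{s-1}\subset C^9$ and the number $a$ depend continuously on $h\in V^s$, and $a=\frac12$ at $h=0$. Let $\chi_t$ be the flow of $-X$, and solve
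\begin{align*}
\dot c=ac,\qquad\dot\vartheta=\frac{\tau_{\bg+h}}{2c},\qquad c(0)=1,\qquad\vartheta(0)=0.
\end{align*}
In the time variable $\vartheta$, the metrics $c^{-1}\chi_t^*(\bg+h(t))$ form a Ricci flow starting at $g$, of class $C^8$ in space. This regularity is enough for the uniqueness proof by the harmonic map flow \cite[Section 6]{Ham95}. So these metrics equal $g(\vartheta)$. Their curvature is bounded on finite $t$-intervals, hence $\vartheta<T$.

Suppose that $h(t)\to0$. Then $\log c(t)\asymp t$ and $\vartheta(\infty)-\vartheta(t)\asymp c(t)^{-1}$. The maximal curvature of $g(\vartheta(t))$ is comparable to $c(t)$, so $\vartheta(\infty)=T$. The metrics $c(t)g(\vartheta(t))$ have bounded curvature and diameter, and their volume is bounded below. For $t\geq1$, Shi's estimates bound all derivatives of their curvature. A subsequence thus converges smoothly modulo diffeomorphisms. The limit is isometric to $\bg$, because $\bg$ is the Gromov-Hausdorff limit.
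\end{proof}

The next lemma is the Lojasiewicz argument of \cite{SW15,HM14,Kro15} in our gauge.

\begin{lem}\label{trap}
For every small $\epsilon>0$ there is a $\delta>0$ with the following property. Let $h\in V$ with $\|h\|_s<\delta$, and suppose that $\nu\leq\nu(\bg)$ along the whole Ricci flow of $\bg+h$. Then $\|\Phi_th\|_s\leq\epsilon$ for all $t\geq0$.
\end{lem}
\begin{proof}
Consider $h(t)=\Phi_th$ as long as $\|h(t)\|_s\leq\epsilon$. By Lemma \ref{corr}, $u(t)=\nu(\bg)-\nu(\bg+h(t))$ is nonnegative. By \eqref{orth}, $-\dot u=(E,E)_{\bg+h}$, and clearly $\|\dot h\|_0\leq C\|E\|_0$. While $u>0$, \eqref{LS} therefore gives
\begin{align*}
\|\dot h\|_0\leq-C\frac{d}{dt}u^{1-\sigma}.
\end{align*}
Once $u$ vanishes, the solution is stationary. Hence $\|h(t)\|_0\leq\|h(0)\|_0+Cu(0)^{1-\sigma}$. If $\delta$ is small, \eqref{energy} yields $\|h(t)\|_s\leq\epsilon/2$, and the claim follows by continuity.
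\end{proof}

\section{Trapped orbits}
In this section, $\Phi$ is any $C^2$-map of a Hilbert space $H$, defined near a fixed point $0$. We consider the closed sets
\begin{align*}
\cT_\epsilon=\left\{u\in H\mid\|\Phi^j(u)\|\leq\epsilon\text{ for all }j\geq0\right\}.
\end{align*}
The following is the center-stable manifold theorem \cite[Theorem 5.1]{HPS77}, applied after cutting off the nonlinear part of $\Phi$. The map need not be invertible.

\begin{lem}\label{cs}
Suppose that the spectrum of $d\Phi_0$ outside the closed unit disc consists of eigenvalues of total multiplicity $d$, where $1\leq d<\infty$. Then there is a $C^1$-submersion $\rho$ from a neighbourhood of $0$ to $\R^d$ such that $\cT_\epsilon\subset\rho^{-1}(0)$ for small $\epsilon$. If the spectrum misses the unit circle, the orbits of all sufficiently small $u\in\rho^{-1}(0)$ stay small and converge to $0$.
\end{lem}

If there are no unstable directions, we project to a center manifold along the stable foliation. Such foliations are well known, see \cite{CHT97}. We include a proof because we need the projection to be $C^1$.

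\begin{lem}\label{retract}
Suppose that $d\Phi_0=\id\oplus S$ on $H=H_0\oplus H_1$, where $\dim H_0<\infty$ and $S$ has spectral radius less than one. Let $W$ be a $C^2$-submanifold with $T_0W=H_0$ which $\Phi$ maps into itself near $0$. Then there are a $C^1$-retraction $\rho$ onto $W$, defined near $0$, and constants $C_0\geq1$, $\kappa<1$ such that the following holds for small $\epsilon$. If $\|u\|\leq\epsilon$ and one of the points $u,\rho(u)$ lies in $\cT_\epsilon$, then both lie in $\cT_{C_0\epsilon}$ and
\begin{align*}
\|\Phi^j(u)-\Phi^j(\rho(u))\|\leq C_0\kappa^j\epsilon\qquad\text{for all }j\geq0.
\end{align*}
\end{lem}
\begin{proof}
After changing coordinates and the scalar product, we may assume that $W=H_0$, $H_0\perp H_1$ and $\|S\|<1$. Choose $\eta>0$ so small that $\kappa=\|S\|+\eta$ and $b=(1-\eta)^{-1}$ satisfy $\kappa b^3<1$. Multiplying $\Phi-d\Phi_0$ by a cutoff function, we may assume that $\Phi$ is defined on $H$, preserves $H_0$, has bounded second derivative and satisfies $\|d\Phi-d\Phi_0\|\leq\eta$. Then $\phi=\Phi|_{H_0}$ is a diffeomorphism, and the chain rule gives
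\begin{align*}
\|d\Phi^j\|\leq b^j,\qquad\|d\phi^{-j}\|\leq b^j,\qquad\|d^2\phi^{-j}\|\leq Cjb^{2j}.
\end{align*}
Write $\Phi^j(u)=x_j+y_j\in H_0\oplus H_1$, and put $e_j=x_{j+1}-\phi(x_j)$. Since
\begin{align*}
e_j+y_{j+1}=\Phi(x_j+y_j)-\Phi(x_j),
\end{align*}
both $\|y_j\|$ and $\|e_j\|$ are at most $\kappa^j\|y_0\|$. Differentiating this identity with respect to $u$, we get for $\|u\|\leq1$
\begin{align*}
\|dy_{j+1}\|,\ \|de_j\|\leq\kappa\|dy_j\|+C\|y_j\|\|dx_j\|\leq\kappa\|dy_j\|+C(\kappa b)^j.
\end{align*}
Hence $\|de_j\|\leq C(j+1)(\kappa b)^j$. Let $\rho_j(u)=\phi^{-j}(x_j)$. Then
\begin{align*}
\rho_{j+1}-\rho_j=\phi^{-j-1}(\phi(x_j)+e_j)-\phi^{-j-1}(\phi(x_j)).
\end{align*}
This difference has norm at most $C(\kappa b)^j\|y_0\|$. On the unit ball, its derivative has norm at most $C(j+1)(\kappa b^3)^j$. So $\rho=\lim\rho_j$ exists on $H$ and is $C^1$ on the unit ball. By construction, $\rho|_{H_0}=\id$, $\rho\circ\Phi=\Phi\circ\rho$ and $\|\rho(u)-u\|\leq C\|y_0\|$. Applying the last estimate at $\Phi^j(u)$ gives
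\begin{align*}
\|\Phi^j(u)-\Phi^j(\rho(u))\|\leq C\kappa^j\|u\|.
\end{align*}
If $\|u\|\leq\epsilon$ and one of the two orbits stays in the $\epsilon$-ball, both stay in the $C_0\epsilon$-ball. There the cutoff has no effect if $\epsilon$ is small.
\end{proof}

Note that a $C^1$-retraction onto $W$ is a submersion near $0$.

\section{Generic instability}
We return to the map $\Phi$ of Lemma \ref{wellposed}. The Ricci flow is smoothing, so a perturbation at a late time need not come from a perturbation of the initial metric. But only finitely many components of the perturbation matter, and these can be prescribed thanks to backward uniqueness. For semilinear equations, this way of continuing stable manifolds can be found in Henry's book \cite[Section 6.1]{Hen81}.

\begin{lem}\label{transfer}
Let $\rho$ be a $C^1$-submersion from a neighbourhood of $0\in V^s$ to $\R^d$, and let $\delta>0$. Then the following holds for every small open neighbourhood $\cN\subset\cM$ of $\bg$. If $g_0(t_0)$ is equivalent to a metric in $\cN$, there are an $H^{s+2}$-neighbourhood $\cU$ of $g_0$ and a $C^1$-map $\Psi:\cU\to V^s$ such that $\|\Psi\|_s<\delta$, $\rho\circ\Psi$ is a submersion, and $\bg+\Psi(g)$ is equivalent to $g(t_0)$ for all smooth $g\in\cU$.
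\end{lem}
\begin{proof}
Since $d\cS_{\bg}$ is the identity on $V$, we can choose $\cN$ so that $d(\rho\circ\cS)$ is onto and $\|\cS\|_s<\delta$ at all its points. Let $c\varphi^*g_0(t_0)\in\cN$. Consider the Ricci-DeTurck flow with background $g_0(t)$,
\begin{align}\label{deturck}
\partial_t\tilde g=-2\ric_{\tilde g}+L_Y\tilde g,\qquad Y=\trace_{\tilde g}(\nabla^{\tilde g}-\nabla^{g_0(t)}).
\end{align}
It is strictly parabolic and has the solution $g_0(t)$. Its linearization along this solution is $\partial_tk=-\Delta_Lk$, where $\Delta_L$ is the Lichnerowicz Laplacian of $g_0(t)$. By the inverse function theorem, as in Lemma \ref{wellposed}, the map $\Theta:\tilde g(0)\mapsto\tilde g(t_0)$ is smooth from a neighbourhood of $g_0$ in $H^{s+2}$ to $H^{s+2}$. For smooth $g$, the metric $\Theta(g)$ is smooth and isometric to $g(t_0)$.

We claim that $d\Theta_{g_0}$ has dense range. Let $v\in H^{-s-2}$ annihilate the range, and let $v(t)$, $t\leq t_0$, solve the adjoint heat equation with $v(t_0)=v$. This solution is smooth for $t<t_0$ and continuous in $H^{-s-2}$. Its pairing with any solution $k(t)$ of the linearized equation is constant, and thus zero. Since $k(0)$ is arbitrary, $v(0)=0$. Backward uniqueness for linear parabolic equations \cite{LM60} gives $v(t)=0$ for all $t<t_0$, so $v=0$.

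Now put $\Psi(g)=\cS(c\varphi^*\Theta(g))$. A continuous linear surjection onto $\R^d$ remains surjective on every dense subspace. Hence $d(\rho\circ\Psi)$ is onto at $g_0$, and therefore near $g_0$.
\end{proof}

Let $\cA(\cN)$ be the set of all $g\in\cM$ such that $\nu(g(t))\leq\nu(\bg)$ for all $t$ and some $g(t_0)$ is equivalent to a metric in $\cN$. If $\cN$ is small, \eqref{LS} and the monotonicity of $\nu$ show that
\begin{align}\label{BinA}
\cB(g')\subset\cA(\cN)\qquad\text{for every soliton }g'\in\cN.
\end{align}

\begin{prop}\label{global}
Let $\rho$ be as in Lemma \ref{transfer}. Suppose that $\cT_\epsilon\subset\rho^{-1}(Q)$ for some $\epsilon>0$ and a closed set $Q\subset\R^d$. If $\cN$ is small, then for each $g_0\in\cA(\cN)$ we have
\begin{align}\label{local}
\cA(\cN)\cap\cU\subset(\rho\circ\Psi)^{-1}(Q),
\end{align}
with $\cU$ and $\Psi$ as in that lemma. If $Q$ is nowhere dense, so is $\cA(\cN)$. If $Q$ has measure zero, $\cA(\cN)$ is null.
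\end{prop}
\begin{proof}
Take $\delta$ from Lemma \ref{trap}. For $g\in\cA(\cN)\cap\cU$, that lemma gives $\Psi(g)\in\cT_\epsilon$, which proves \eqref{local}.

Every dense subspace $D\subset C^\infty(S^2M)$ contains a $d$-dimensional subspace $L$ on which $d(\rho\circ\Psi)_{g_0}$ is an isomorphism. After shrinking $\cU$, the map $\rho\circ\Psi$ is a local diffeomorphism on $\cU\cap(g+L)$ for every $g$. Let $R=\cM\cap(\rho\circ\Psi)^{-1}(Q)$, which is closed in $\cM\cap\cU$. If $Q$ is nowhere dense, $R$ has no interior points. So $\cA(\cN)$ is nowhere dense near each of its points, and hence nowhere dense.

Suppose that $Q$ has measure zero, and let $\gamma$ be a Gaussian measure of full support. We take for $D$ its Cameron-Martin space. This space is dense, and translations by its elements preserve the $\gamma$-null sets \cite[Sections 2.4 and 3.6]{Bog98}. The Borel set $R$ meets each translate of $L$ in a set of Lebesgue measure zero. By Fubini's theorem, $\int_L\gamma(R-l)\,dl=0$. Thus $\gamma(R-l)=0$ for some $l\in L$, and so $\gamma(R)=0$. Since countably many such sets cover $\cA(\cN)$, the proof is complete.
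\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
The operator $d\Phi_0=e^N$ has exactly $d$ eigenvalues outside the closed unit disc. We apply Proposition \ref{global} to the map $\rho$ of Lemma \ref{cs} and to $Q=\{0\}$. In view of \eqref{BinA}, this proves the first two assertions. If $K=0$, then $e^N$ has no spectrum on the unit circle. For small $\delta$, Lemmas \ref{cs} and \ref{corr} then show that every smooth zero of $\rho\circ\Psi$ lies in $\cB(\bg)$. Together with \eqref{local}, this proves the third assertion.

Finally, $\cM$ is second countable. So the linearly unstable solitons with $\tau=1$ are covered by countably many neighbourhoods $\cN$ for which $\cA(\cN)$ is nowhere dense and null. The last assertion follows from \eqref{BinA}.
\end{proof}

Known smoothing estimates allow us to pass to the $C^0$-topology.

\begin{lem}\label{C0}
Let $\mathcal O\subset\cM$ be invariant under diffeomorphisms, and suppose that $g\in\mathcal O$ whenever $g(t)\in\mathcal O$ for some $t$. Then the interior of $\mathcal O$ is $C^0$-open in $\cM$.
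\end{lem}
\begin{proof}
Let $\mathcal O$ contain an open $C^k$-ball around $g$. Fix $t>0$ so small that $g(t)$ lies in this ball. By \cite[Section 3]{BG19}, which builds on \cite{Sim02}, we may also assume the following. If $\|g'-g\|_{C^0}$ is small, the solution $\tilde g$ of \eqref{deturck} with background $g(\cdot)$ and initial value $g'$ exists up to time $t$, and $\|\tilde g(t)-g(t)\|_{C^k}\leq C\|g'-g\|_{C^0}$. For $g'$ close enough to $g$ in $C^0$, we get $\tilde g(t)\in\mathcal O$, and hence $g'\in\mathcal O$.
\end{proof}

\begin{rem}
The lemma applies to any union of basins and to its complement. So a generically unstable soliton is avoided by a set of metrics which is $C^0$-open and $C^\infty$-dense. It also shows that in Kr\"oncke's stability theorem, $C^0$-closeness to a local maximizer is enough for convergence to a soliton.
\end{rem}

\section{The neutrally stable case}\label{neutral}
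In this section, $\bg$ is linearly stable. Let $\pi$ be the orthogonal projection of $V^0$ onto $K$, and $\pi^\perp=\id-\pi$. For small $h\in V^{s+1}$, let $\cE(h)\in V^{s-1}$ be the gradient of $h\mapsto\nu(\bg+h)$ with respect to $(\cdot,\cdot)$. We have
\begin{align*}
\cE(h)=\Pi_0(M_hE(\bg+h)),
\end{align*}
where the bundle endomorphism $M_h$ is defined by $(M_h\cdot,\cdot)=(\cdot,\cdot)_{\bg+h}$. Thus $\cE$ is analytic and $d\cE_0=N$. By the implicit function theorem, there is a unique analytic germ $\psi:K\to V^{s+1}\cap K^\perp$ with $\psi(x)=O(|x|^2)$ and $\pi^\perp\cE(x+\psi(x))=0$. The reduced entropy is
\begin{align*}
F(x)=\nu(\bg+x+\psi(x))-\nu(\bg),\qquad\text{so that}\qquad\nabla F(x)=\pi\cE(x+\psi(x)).
\end{align*}
It is invariant under the isometries of $\bg$. Since $\nu'=0$ and $\nu''(x,\cdot)=0$ at $\bg$, its Taylor series starts with
\begin{align}\label{cubic}
F(x)=\frac16\frac{d^3}{du^3}\bigg\vert_{u=0}\nu(g_u)+O(|x|^4),
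\end{align}
where $g_u$ is any smooth curve through $\bg$ with velocity $x$. From now on, $F\not\equiv0$. The relation between the leading term $P$ and slow convergence goes back to Adams and Simon \cite{AS88}, see also \cite{CCR15,CH24,Li26}.

We use Mielke's center manifold theorem in Hilbert spaces \cite[Chapter 2]{HI11}. It applies because $N$ is self-adjoint on $V^{s-1}$ with domain $V^{s+1}$ and discrete spectrum, while $G-N:V^{s+1}\to V^{s-1}$ is smooth and vanishes to second order at $0$. It gives a $C^{p+2}$-map $w:K\to V^{s+1}\cap K^\perp$ with $w(x)=O(|x|^2)$ whose graph $W$ is locally invariant under \eqref{flow}. In other words, near $0$,
\begin{align}\label{inv}
G(x+w(x))=Z(x)+dw_x(Z(x)),\qquad\text{where }Z(x)=\pi G(x+w(x)).
\end{align}
On $W$, the semiflow $\Phi_t$ is the flow of $\dot x=Z(x)$.

\begin{lem}\label{gradlike}
Near $0\in K$, we have $|Z(x)-\nabla F(x)|\leq C|x||\nabla F(x)|$ and
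\begin{align}\label{nuonW}
\nu(\bg+x+w(x))-\nu(\bg)=P(x)+O(|x|^{p+1}).
\end{align}
\end{lem}
\begin{proof}
Let $g=\bg+h$ and $E=E(g)$. In $H^{s-1}$, both $G(h)$ and $\cE(h)$ differ from $\Pi_0E$ by at most $C\|h\|_{s+1}\|E\|_{s-1}$. By \eqref{orth}, $(E,g)_g=0$, and the weighted divergence of $E$ with respect to $(g,f_g)$ vanishes. Hence
\begin{align*}
\|E-\Pi_0E\|_{s-1}\leq C\left(\|\delta_fE\|_{H^{s-2}}+|(E,\bg)|\right)\leq C\|h\|_{s+1}\|E\|_{s-1}.
\end{align*}
It follows that $\|\cE(h)-G(h)\|_{s-1}\leq C\|h\|_{s+1}\|G(h)\|_{s-1}$. With \eqref{inv}, we obtain
\begin{align}\label{EZ}
\|\cE(x+w(x))-Z(x)\|_{s-1}\leq C|x||Z(x)|.
\end{align}
The maps $y\mapsto\pi^\perp\cE(x+y)$ on $V^{s+1}\cap K^\perp$ have uniformly Lipschitz inverses near $0$. So the $\pi^\perp$-part of \eqref{EZ} gives $\|w(x)-\psi(x)\|_{s+1}\leq C|x||Z(x)|$. The $\pi$-part then gives $|\nabla F(x)-Z(x)|\leq C|x||Z(x)|$, which implies the first assertion. In particular, $\|w(x)-\psi(x)\|_{s+1}\leq C|x|^p$. Since $\nu'$ vanishes at $\bg$, \eqref{nuonW} follows.
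\end{proof}

We also need Thom's gradient conjecture, proved in \cite{KMP00}, in the perturbed form due to Choi and Hung \cite[Theorem 7.1]{CH24}: Let $F\not\equiv0$ be analytic with leading term $P$ of degree at least three. If $x(t)\neq0$, $x(t)\to0$ and $|\dot x-\nabla F(x)|\leq C|x||\nabla F(x)|$, then $x(t)/|x(t)|$ converges to a critical point of $P|_\Sigma$ at which $P\leq0$.

By Lojasiewicz's theorem, every gradient line of $P|_\Sigma$ converges to a critical point. There are only finitely many critical values. Hence the complement of $\Sigma_-$ is open, and $\Sigma_-$ is nowhere dense if it has no interior points.

\begin{prop}\label{ode}
Let $\epsilon>0$ be small.
\begin{enumerate}
\item[(i)] If $\Sigma_-$ has interior points, there is a nonempty open subset of $K$ whose trajectories under $\dot x=Z(x)$ satisfy $|x(t)|\leq\epsilon$ for $t\geq0$, as well as $|x(t)|\asymp t^{-1/(p-2)}$ and $-P(x(t))\asymp|x(t)|^p$ as $t\to\infty$.
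\item[(ii)] Assume \eqref{H}. If $\Sigma_-$ is nowhere dense (resp.\ of measure zero), so is the closed set $Q\subset K$ of all points whose trajectories satisfy $|x(t)|\leq\epsilon$ for $t\geq0$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{gradlike}, $Z=\nabla P+O(|x|^p)$. By Taylor's formula, $\hat Z(r,\theta)=r^{1-p}Z(r\theta)$ extends to a $C^2$-map on $(-r_0,r_0)\times\Sigma$ with $\hat Z(0,\theta)=\nabla P(\theta)$. In polar coordinates $x=r\theta$ and in the time $\int r^{p-2}dt$, the equation $\dot x=Z(x)$ becomes
\begin{align}\label{polar}
r'=r\,(\hat Z,\theta),\qquad\theta'=\hat Z-(\hat Z,\theta)\theta.
\end{align}
The hypersurface $\{r=0\}$ is invariant. We identify it with $\Sigma$. On it, \eqref{polar} is the gradient flow of $P|_\Sigma$, and $(\hat Z,\theta)=pP(\theta)$. For a stationary point $e$ of \eqref{polar}, let $\cT_\eta(e)$ be the set of points whose orbit under the time-one map stays within distance $\eta$ of $e$.

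Call a critical point $e$ of $P|_\Sigma$ semistable if $P(e)<0$ and the Hessian of $P|_\Sigma$ at $e$ is nonpositive. At such a point, the linearization of \eqref{polar} is block triangular, and its diagonal blocks are $pP(e)<0$ and this Hessian. Therefore Lemma \ref{retract} applies to the time-one map of \eqref{polar} and to a center manifold $W_e\subset\Sigma$ of the gradient flow on $\Sigma$. We obtain a retraction $\rho_e$ onto $W_e$. Both $\rho_e$ and $\rho_e|_\Sigma$ are submersions near $e$.

(i) We claim that there is a critical point $e$ with $P(e)<0$ such that $\cT_\eta(e)\cap\Sigma$ has interior points in $\Sigma$ for all $\eta>0$. Otherwise, each such $e$ has a radius $\eta(e)$ for which this set is nowhere dense. Finitely many of the open balls $B_{\eta(e)}(e)$ cover the negative critical points. Every trajectory in $\Sigma_-$ enters one of the corresponding sets $\cT_{\eta(e)}(e)$ at an integer time. Then $\Sigma_-$ is meagre, contrary to Baire's theorem.

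By Lemma \ref{cs}, applied on $\Sigma$, the point $e$ is semistable. Let $O$ be the interior of $\cT_\eta(e)\cap\Sigma$. Then $\rho_e(O)$ is open in $W_e$ and contained in $\cT_{C_0\eta}(e)$. The open set
\begin{align*}
B_{2C_0\eta}(e)\cap\rho_e^{-1}(\rho_e(O))
\end{align*}
contains $O$ and lies in $\cT_{2C_0^2\eta}(e)$. Its part with $r>0$ is nonempty. If $\eta$ is small, its trajectories stay as close to $e$ as we like. Along them, $-P(\theta)\asymp1$ and $-\dot r\asymp r^{p-1}$. This proves (i).

(ii) Let ``small'' mean meagre (resp.\ of measure zero). Consider a trajectory which starts in $Q\setminus\{0\}$. By Lemma \ref{gradlike}, $\frac{d}{dt}F\geq\frac12|\nabla F||\dot x|$. The Lojasiewicz inequality for $F$ shows that $x(t)$ has finite length, so it converges to a zero of $Z$. If the limit is the origin, the direction converges by the theorem of Choi and Hung. Since $|\dot r|\leq Cr^{p-1}$, the time $\int r^{p-2}dt$ tends to infinity. So in all cases, the solution of \eqref{polar} converges to a stationary point $e=(r,\theta)$, where $0<r\leq\epsilon$, or $r=0$ and $P(\theta)\leq0$. We claim that for each such $e$, some $\cT_\eta(e)$ is small. By Lemma \ref{cs}, this holds whenever the linearization at $e$ has an eigenvalue with positive real part.

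Suppose that $r=0$ and $P(\theta)=0$. Then $\nabla P(\theta)=0$ and $\nabla^2P(\theta)\theta=0$, and the Hessian of $P|_\Sigma$ is the restriction of $\nabla^2P(\theta)$. By \eqref{H}, the linearization has a positive eigenvalue.

Suppose that $0<r\leq\epsilon$. Then $\hat Z(e)=0$. If $\epsilon$ is small, $e$ is therefore close to the compact set of points just considered. By continuity, the linearization has an eigenvalue with positive real part.

Suppose that $r=0$ and $P(\theta)<0$. Only the semistable case remains. For small $\eta$, Lemma \ref{retract} gives
\begin{align*}
\Sigma\cap B_{2\eta}(e)\cap\rho_e^{-1}(\cT_\eta(e)\cap W_e)\subset\Sigma\cap\cT_{2C_0\eta}(e)\subset\Sigma_-.
\end{align*}
The submersion $\rho_e|_\Sigma$ is locally a projection and fixes $W_e$. As $\Sigma_-$ is small, the closed set $\cT_\eta(e)\cap W_e$ must be small in $W_e$. Its preimage under the submersion $\rho_e$ is then small as well, and it contains $\cT_{\eta/C_0}(e)$. This proves the claim.

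Countably many of the corresponding open balls cover all the possible limits $e$. So $Q\setminus\{0\}$ is covered by the preimages of countably many small sets under the integer time maps of \eqref{polar}. Hence $Q$ is small. A closed meagre set is nowhere dense, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Apply Lemma \ref{retract} to $\Phi$ and $W$. Identifying $W$ with $K$ by means of $\pi$, we obtain a $C^1$-submersion $\rho$ from a neighbourhood of $0\in V^s$ to $K$ with $d\rho_0|_K=\id$.

(ii) By Lemmas \ref{retract} and \ref{wellposed}, $\cT_{\epsilon'}\subset\rho^{-1}(Q)$ for small $\epsilon'$, where $Q$ is the set in Proposition \ref{ode}. The assertion follows from Proposition \ref{global} and \eqref{BinA}.

(i) Fix a small $\epsilon'>0$. Let $U\subset K$ be the open set of Proposition \ref{ode}, for an $\epsilon$ much smaller than $\epsilon'$. Consider the open set
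\begin{align*}
\left\{g\in\cM\mid\cS(g)\text{ is defined},\ \|\cS(g)\|_s<\epsilon',\ \rho(\cS(g))\in U\right\}.
\end{align*}
Because $\rho|_K$ is a local diffeomorphism, it contains a metric $\bg+x$ with $x\in K$ and $|x|\leq C\epsilon$. Let $g$ belong to this set. By Lemma \ref{retract}, the orbit of $\cS(g)$ approaches a trajectory from $U$ exponentially fast. Hence $\Phi_t(\cS(g))\to0$. By \eqref{nuonW} and Proposition \ref{ode},
\begin{align*}
\nu(\bg)-\nu(\bg+\Phi_t(\cS(g)))\asymp t^{-\frac{p}{p-2}},
\end{align*}
first for large integers $t$, and then by monotonicity for all large $t$. Lemma \ref{corr} gives $g\in\cB(\bg)$ and \eqref{rate}. It remains to apply Lemma \ref{C0} to the set of all $g\in\cB(\bg)$ which satisfy \eqref{rate}, and to let $\epsilon\to0$.
\end{proof}

\begin{rem}\label{morse}
Gradient lines of an analytic function which start near a local maximum stay near it. So a negative local maximum of $P|_\Sigma$ is an interior point of $\Sigma_-$. On the other hand, suppose that the Hessian of $P|_\Sigma$ has a positive eigenvalue at every negative critical point. Then $\Sigma_-$ has measure zero, by Lemma \ref{cs} and the covering argument above. In particular, if $P|_\Sigma$ is a Morse-Bott function with regular value $0$, then $\bg$ is generically unstable if and only if $P|_\Sigma$ has no negative local maximum.
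\end{rem}

\begin{rem}
For general gradient flows, the leading term does not decide the question without a condition like \eqref{H}. The origin attracts the whole plane under the gradient flow of $-x^4-y^6$, but only a line under that of $-x^4+y^6$.
\end{rem}

\section{Examples}
A large isometry group forces generic instability.

\begin{cor}\label{irred}
Let $\bg$ be linearly stable with $\dim K\geq2$. Suppose that the isometry group acts irreducibly on $K$ and that the cubic term in \eqref{cubic} is not identically zero. Then $\bg$ is generically unstable and $\cB(\bg)$ is null.
\end{cor}
\begin{proof}
Here $p=3$. The linear form $x\mapsto\trace\,\nabla^2P(x)$ is invariant, hence zero. The proper subspace $\{x\mid\nabla^2P(x)=0\}$ is invariant, hence trivial. So for $x\neq0$, the form $\nabla^2P(x)$ is nonzero and trace-free, which gives \eqref{H}. Since $P$ is harmonic, the Hessian of $P|_\Sigma$ has trace $-3(\dim K+1)P$. It therefore has a positive eigenvalue wherever $P<0$. Now apply Remark \ref{morse} and Theorem \ref{ThmC}.
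\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmD}]
The Fubini-Study metric is linearly stable \cite{CHI04} and has no infinitesimal Einstein deformations \cite{Koi80}. By \cite[Lemma 6.2]{Kro15}, $K$ is equivariantly isomorphic to the first eigenspace of the Laplacian. This is the irreducible representation $\mathfrak{su}(m+1)$. For $m\geq2$, the third variation of $\nu$ does not vanish on $K$, see \cite[Section 6]{Kro15} and \cite{KS19}. So Corollary \ref{irred} applies.
\end{proof}

To prove Theorem \ref{ThmB}, we destroy this symmetry by passing to a finite quotient on which a single deformation survives. The infinitesimal Einstein deformations of $SU(m)$ were found by Koiso \cite{Koi80}, and their cubic obstruction was computed by Batat, Hall, Murphy and Waldron \cite{BHMW21}. We derive directly what we need.

\begin{proof}[Proof of Theorem \ref{ThmB}]
Let $B$ be the Killing form of $\fg=\mathfrak{su}(m)$. The bi-invariant metric $\bg=-B$ on $PU(m)$ satisfies $\ric=\frac14\bg$. We keep this scale, which does not affect the assertions.

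For $q\geq2$, let $\mathsf H_q\subset U(q)$ be generated by the cyclic permutation of the coordinates and by $\mathrm{diag}(1,\zeta,\ldots,\zeta^{q-1})$, where $\zeta=e^{2\pi i/q}$. This group has order $q^3$ and acts irreducibly on $\mathbb C^q$. Let $\Gamma_1$ and $\Gamma_2$ be the images of $\mathsf H_m$ and $\mathsf H_{m-1}\times\{1\}$ in $PU(m)$. The group $\Gamma_1\times\Gamma_2$ acts isometrically by $x\mapsto\gamma_1x\gamma_2^{-1}$. If $(\gamma_1,\gamma_2)$ fixes a point, then $\gamma_1$ and $\gamma_2$ are conjugate. Their orders are coprime, so both are trivial. Thus
\begin{align*}
M=\Gamma_1\backslash PU(m)/\Gamma_2
\end{align*}
is an Einstein manifold of dimension $n=m^2-1$. By Schur's lemma,
\begin{align}\label{schur}
\fg^{\Gamma_1}=0,\qquad\fg^{\Gamma_2}=\R A_0,\qquad A_0=i\,\mathrm{diag}(1,\ldots,1,1-m).
\end{align}

We first show that $M$ is linearly stable with $\dim K=1$. We have $N=-\frac12(\Delta_L-\frac12)$. On a symmetric space, $\Delta_L$ is the Casimir operator \cite{Koi80}. On $PU(m)$ this means $\Delta_L=\frac12(C_l+C_r)$, where $C_l$ and $C_r$ are the Casimir operators of the left and right translations with respect to $-B$. A nontrivial irreducible representation of $PU(m)$ has an integral highest weight $\lambda_1\geq\dots\geq\lambda_m$ with sum zero, so $\lambda_1\geq1$ and $\lambda_m\leq-1$. Its Casimir constant is
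\begin{align*}
\frac{1}{2m}\Big(\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)\Big)\geq\frac{2+2(m-1)}{2m}=1,
\end{align*}
with equality only for the adjoint representation. Hence the only eigenvalues of $\Delta_L$ in $(-\infty,\frac12]$ are $0$ and $\frac12$. The first eigenspace is $\R\bg$. The second is spanned by the left-invariant and the right-invariant tensors which lie in copies of $\fg$ in $S^2\fg^*$. For $m\geq3$ there is exactly one such copy, given by
\begin{align*}
h_A(X,Y)=i\,\trace(A(XY+YX)),\qquad A\in\fg.
\end{align*}
By \eqref{schur}, the tensors in the second eigenspace which descend to $M$ are the multiples of the left-invariant tensor $h_0=h_{A_0}$. The trace of $h_A$ is an invariant linear function of $A$, hence zero. Since $\nabla_XY=\frac12[X,Y]$, the divergence $\delta h_A(Y)$ is a multiple of $\trace(h_A\circ\mathrm{ad}_Y)$, which vanishes because $\mathrm{ad}_Y$ is skew. So $h_0\in V$. As $V\perp\bg$, we conclude that $N|_V\leq0$ and $K=\R h_0$.

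Next we compute the cubic term. Put $k=m-2$ and decompose $\fg=\fg_1\oplus\fg_2\oplus\fg_3$ orthogonally, where $\fg_1=\mathfrak{su}(m-1)$ and $\fg_3=\R A_0$. The dimensions are $d_1=mk$, $d_2=2(m-1)$ and $d_3=1$. On these summands, $2mh_0$ has the eigenvalues $2$, $-k$ and $-2k$ with respect to $\bg$. The left-invariant metrics
\begin{align*}
g_u=e^{mu}\bg|_{\fg_1}+\bg|_{\fg_2}+e^{-ku}\bg|_{\fg_3}
\end{align*}
descend to $M$, and the curve $e^{-ku}g_u$ has velocity $2mh_0$ at $u=0$. By \cite{WZ86}, the metric $\sum_ix_i\bg|_{\fg_i}$ has scalar curvature
\begin{align*}
\frac12\sum_i\frac{d_i}{x_i}-\frac14\sum_{i,j,l}[ijl]\frac{x_l}{x_ix_j}.
\end{align*}
Here $[ijl]$ is the sum of the squared structure constants for $\bg$-orthonormal bases of $\fg_i,\fg_j,\fg_l$. It is symmetric in its indices, and $\sum_{j,l}[ijl]=d_i$. Up to permutation, only $[111]$, $[122]$ and $[322]$ are nonzero. The Killing form of $\fg_1$ is $\frac{m-1}{m}B|_{\fg_1}$. Thus $[111]=(m-1)k$, $[122]=k$ and $[322]=1$, and we obtain
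\begin{align*}
4\,\scal_{g_u}=(m-1)ke^{-mu}+4(m-1)-ke^{mu}-e^{-ku}.
\end{align*}
Since the scalar curvature is constant, the Euler-Lagrange equations of $\nu$ are solved by a constant function together with $\tau=n/(2\,\scal_{g_u})$. By local uniqueness, this is the minimizing pair for small $u$. Hence $\nu(g_u)$ equals $\frac n2\log(\scal_{g_u}\mathrm{vol}(g_u)^{2/n})$ up to an additive constant. As $\mathrm{vol}(g_u)^{2/n}=e^{ku}\mathrm{vol}(\bg)^{2/n}$, we get $\nu(g_u)=\frac n2\log S(u)+\mathrm{const}$ with
\begin{align*}
S(u)=(m-1)ke^{-2u}+4(m-1)e^{ku}-ke^{2(m-1)u}-1.
\end{align*}
We have $S(0)=n$, $S'(0)=S''(0)=0$ and $S'''(0)=-4m^2(m-1)k$. Therefore
\begin{align*}
\nu(g_u)=\nu(\bg)-\frac13m^2(m-1)(m-2)u^3+O(u^4).
\end{align*}

In particular, $\bg$ is not a local maximizer of $\nu$, so it is dynamically unstable by \cite[Theorem 1.3]{Kro15}. By \eqref{cubic}, $P$ is a nonzero cubic on the line $K$. The sphere $\Sigma$ consists of two points, and $\Sigma_-$ is one of them. Theorem \ref{ThmC}(i) finishes the proof.
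\end{proof}

\begin{rem}
On the open set just obtained, $\nu(\bg)-\nu(g(t))\asymp|\log(T-t)|^{-3}$, which is a polynomial rate for the normalized flow. So slow convergence to an Einstein metric can persist under all small perturbations of the initial metric.
\end{rem}

\begin{rem}
On $PU(m)$ itself, $K=\fg\oplus\fg$ is irreducible under the group generated by the translations and the inversion. By Corollary \ref{irred}, $PU(m)$ is generically unstable. Hence generic instability can be lost in a finite quotient, even when dynamical instability is not.
\end{rem}

\end{document}
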